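\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\rb}{\overline{r}}
\newcommand{\Rl}{R_{\mathrm{loc}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
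\newcommand{\partie}[1]{\bigskip\par{\large\bfseries #1}\par}

\begin{document}

\title{Fermat's theorem over totally real fields with a prime of norm 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a totally real number field having a prime ideal of norm $2$. We prove that $x^p+y^p+z^p=0$ has only trivial solutions in $K$ for every large prime $p$. This covers all totally real fields in which $2$ is totally ramified, with no further hypothesis. We also obtain the same conclusion for a set of totally real cubic fields of density $1$. The proof attaches to a solution a hypergeometric Galois representation of dimension $3$, shows that it is automorphic, and lowers its level, even when it is reducible modulo $p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a totally real number field and $p$ a prime number. A solution in $K$ of
\begin{equation}\label{fermat}
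x^p+y^p+z^p=0
\end{equation}
is trivial if $xyz=0$. The \emph{asymptotic Fermat theorem over $K$} asserts that all solutions are trivial once $p$ exceeds a constant depending on $K$. It is expected for every such $K$. We prove it whenever $K$ has a prime ideal of norm $2$.

\subsection{The criteria of Freitas--Siksek and of Kraus}
Freitas and Siksek \cite{FS} derive the asymptotic theorem from a condition on the solutions of $\lambda+\mu=1$ in elements that are units outside $2$. When $2$ is totally ramified, Kraus \cite[th.~3 and 4]{Kr} derives it from a condition (C) on the Hilbert newforms of level the prime above $2$, together with a modularity hypothesis or the equality $h_K^+=1$. Freitas, Kraus and Siksek \cite{FKS} then showed that it suffices, for these fields, that the $2$-part of $h_K^+$ divide the order of that prime in the narrow class group. They also treated a positive proportion of totally real cubic fields. For almost all real quadratic fields, see \cite{Quad}.

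These criteria rest on the absence of certain elliptic curves with good reduction outside $2$. Such curves can exist: (C) fails for $\Q(\sqrt{114})$ and for infinitely many other fields \cite[\S1.2]{Kr}. The difficulty is that level lowering does not remove the primes above $2$ from the conductor of the Frey curve.

\subsection{A Frey representation of dimension 3}
We use instead the motive attached to ${}_3F_2(\frac13,\frac13,\frac13;1,1;t)$ at $t=-x^p/z^p$. Up to scalars, its three local monodromies are unipotent, as for the Legendre family. However, its bad prime is $3$ rather than $2$. A prime of norm $2$ must divide $xyz$, and it now disappears from the level. This contradicts the temperedness of cusp forms for large $p$.

Two things have to be proved. The first is that the motive is automorphic over $K(\zeta_3)$. The second is a level lowering theorem that needs no irreducibility modulo $p$, since there is no analogue of Merel's theorem here. The residually reducible lifting theorems of \cite{Th2,ANT} concern ordinary representations, and ours need not be ordinary. Proposition~\ref{pres} is the tool that deals with this.

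Frey representations attached to rigid local systems, and the use of congruences between such systems to prove modularity, are due to Darmon \cite{Da} in rank $2$; see also \cite{GPR}. The lifting arguments are built on the Taylor--Wiles--Kisin method, on \cite{Ta,Ge,Th1,Th3,KW}, and on Harris's tensor product trick as used in \cite{BLGGT}. A recent theorem of Bartlett, Le Hung and Levin \cite{BLL} is essential.

\partie{Part 1. Statement of the results}

\section{The asymptotic Fermat theorem}

\begin{theorem}\label{main}
Let $K$ be a totally real field having a prime ideal of norm $2$. Then the asymptotic Fermat theorem holds over $K$. The same is true for $Ax^p+By^p+Cz^p=0$, for any fixed $A,B,C\in O_K$ prime to $2$.
\end{theorem}

In particular, only the first hypothesis of Theorems 3 and 4 of \cite{Kr} is needed. Theorem~\ref{main} comes from a statement about all totally real fields.

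\begin{theorem}\label{general}
Let $K$ be totally real, $S$ a finite set of primes not dividing $2$, and $\fq\notin S$ a prime. For every large enough prime $p$, the following holds. If $t\in K\smallsetminus\{0,1\}$ satisfies
\begin{equation}\label{div}
v(t)\equiv v(1-t)\equiv 0\pmod p\quad\text{for all finite }v\notin S,
\end{equation}
then $t$ and $1-t$ are units at $\fq$.
\end{theorem}

To deduce Theorem~\ref{main}, let $S$ be the set of primes dividing $ABC$ and take $t=-Ax^p/Cz^p$. At a prime of norm $2$, the elements $t$ and $1-t$ cannot both be units.

\begin{corollary}\label{cubic}
The asymptotic Fermat theorem holds for a set of totally real cubic fields of density $1$, the fields being ordered by discriminant.
\end{corollary}

The bounds on $p$ are ineffective, because we use Faltings's finiteness theorem. We do not prove the conjecture for all totally real fields. For example, nothing below excludes a solution that behaves at all small primes like a solution of $\lambda+\mu=1$ in units of $O_K$.

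\section{Conventions}

Each totally real field $K$ comes with a totally imaginary quadratic extension $F$. For odd $n$, put $\GG_n=\GL_n\rtimes\{1,j\}$, where $j$ acts by inverse transpose. A \emph{representation} is a continuous map $r:G_K\to\GG_n(A)$, unramified almost everywhere, with $r^{-1}(\GL_n(A))=G_F$. Irreducibility, weights and local properties refer to $r|_{G_F}$. As $n$ is odd, every absolutely irreducible conjugate self-dual representation of $G_F$ extends in this way. Twists are by conjugate self-dual characters, and $\epsilon$ is the cyclotomic character.

We call $r$ \emph{automorphic} if $r|_{G_F}\otimes\epsilon^{(1-n)/2}$ comes from a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_n$ over $F$. Local-global compatibility and purity then hold at all finite places \cite{Ca}.

A \emph{base change} is a solvable totally real extension. It can be chosen with given completions at finitely many places and linearly disjoint from a given finite extension \cite[Lemma 4.1.2]{CHT}. We always take it disjoint from the field cut out by the residual representation and $\mu_{p^\infty}$. It does not affect automorphy if $r$ stays irreducible \cite[Lemma 2.2.2]{BLGGT}.

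Let $r$ be $p$-adic of dimension $3$. It is \emph{Steinberg} at $v$ if the monodromy operator of its Weil--Deligne representation has rank $2$. It is \emph{ordinary} at $v\mid p$ if it is upper triangular on an open subgroup, with inertia acting on the diagonal by $(\epsilon^m,1,\epsilon^{-m})$, $m\geq1$. We write PD for potentially diagonalizable \cite[\S1.4]{BLGGT}. We call $r$ \emph{good} at $v\mid p$ if its Hodge--Tate weights are $\{-1,0,1\}$ at every embedding and it is ordinary or PD. For these weights, we use two facts:
\begin{itemize}
\item Steinberg implies ordinary, by weak admissibility;
\item for $p\geq5$, potentially crystalline implies PD \cite[Thm.~1.1]{BLL}.
\end{itemize}

\partie{Part 2. Hypergeometric representations}

\section{Definition}\label{def}

Let $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ be roots of unity different from $1$, of order dividing $N\geq 3$. Let $\lambda$ be a prime of $\Q(\mu_N)$, and $L_{\alpha_i}$ the $\lambda$-adic Kummer sheaf with monodromy $\alpha_i$ at $0$. On $X=\mathbb P^1\smallsetminus\{0,1,\infty\}$, consider the sheaf $\HH_\alpha$ with stalks
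$$H^2_c\Bigl(\{x_1x_2x_3=t,\ x_i\neq1\},\ \bigotimes_i L_{\alpha_i}(1-x_i)\Bigr)(1).$$
By \cite[Thm.~8.4.2]{Ka}, it is lisse of rank $3$ and pure of weight $0$, and the other cohomology groups vanish. Its monodromy is regular unipotent at $0$, a pseudo-reflection of determinant $\prod\alpha_i$ at $1$, and has eigenvalues $\alpha_i^{-1}$ at $\infty$. The closures of the fibres in $(\mathbb P^1)^3$ give a relative normal crossings compactification. So $\HH_\alpha$ is lisse on the integral model of $X$, away from $N$ and the characteristic of $\lambda$.

Suppose that no $\alpha_i$ is $1$ modulo $\lambda$. On the reduction of a lattice, the monodromy at $0$ and the inverse of that at $\infty$ have no common eigenvalue, and their difference has rank $1$. By Levelt's argument \cite[\S3]{BH}, the reduction is geometrically irreducible, each of the two matrices has one Jordan block per eigenvalue, and the eigenvalues determine the pair. The traces of Frobenius are character sums, so the reduction depends only on $\alpha$ modulo $\lambda$.

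Purity shows that $\HH_\alpha$ is conjugate self-dual. For $K\supset\Q(\mu_N)^+$, $F=K(\mu_N)$ and $t\in X(K)$, we get a compatible system of representations $r_{\alpha,\lambda}(t)$. Their weights are $\{-1,0,1\}$ at every embedding. Indeed, regular unipotent monodromy in a polarized variation of Hodge structure of rank $3$ forces three distinct Hodge types.

\begin{lemma}\label{compat}
Suppose that one $r_{\alpha,\lambda}(t)$ is Steinberg at some place. Then, at every finite place, the Frobenius semisimple Weil--Deligne representation is independent of $\lambda$, including for $\lambda$ of the same residue characteristic.
\end{lemma}

\begin{proof}
The system is pure, regular and polarized. Over a finite Galois extension it is therefore a sum of automorphic systems \cite[Thm.~2.1]{PT}. The Steinberg place shows that there is only one summand. Descend to the fixed field of a decomposition group, which is solvable, and apply \cite{Ca}.
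\end{proof}

This hypothesis will hold for every specialization that we use.

\section{Local behaviour}

Let $T$ be the coordinate $t$, $1-t$ or $1/t$ at a cusp, and $V_\tau$ the fibre of $\HH_\alpha$ at the tangent vector $\tau\,\partial/\partial T$. Fix a finite place $v$. We use three standard facts.

\begin{itemize}
\item[(T1)] As $t\in K_v$ tends to the cusp, $r_{\alpha,\lambda}(t)$ and $V_{T(t)}$ become congruent modulo arbitrarily high powers of $\lambda$. This is Krasner's lemma.
\item[(T2)] If $v$ and $\lambda$ have different characteristics, they are isomorphic on a small punctured disc. Indeed, the cover modulo $\lambda$ is of Kummer type near the cusp, and so are all Galois covers of a punctured disc of degree prime to $v$ \cite{Lu}. The monodromy operator of $V_\tau$ has the form $N_1+v(\tau)N_0$, where $N_0$ is the geometric one.
\item[(T3)] If moreover $v\nmid N$, then on the whole residue disc inertia acts through the $v(T(t))$-th power of the local monodromy. This is Abhyankar's lemma.
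\end{itemize}

\begin{lemma}\label{local}
Let $t$ satisfy the hypothesis of Lemma~\ref{compat}, and let $\lambda$ and $v$ have the same residue characteristic. Put $r=r_{\alpha,\lambda}(t)$.
\begin{enumerate}
\item If $t$ is close enough to $0$, or if $v\nmid N$ and $v(t)>0$, then $r$ is Steinberg at $v$. When the $\alpha_i$ are equal, the same holds for $v\nmid N$ and $v(t)<0$.
\item If the $\alpha_i$ are distinct and $t\in K_v$ is close enough to $\infty$, then $r$ is PD at $v$.
\item If $v\mid2$, $v(t)=v(4)$, and $\alpha_1,\alpha_2,-\alpha_3$ have odd order, then $r$ is ordinary at $v$.
\item Let $v\mid\ell$ with $\ell\geq5$, and let $\zeta_\ell^{n_i}$ be the $\ell$-primary part of $\alpha_i$. Suppose that $\ell\nmid n_1n_2n_3(n_1+n_2+n_3)$, that $v(t)=0$, and that the roots of $s^3=t\prod(s+n_i)$ have three distinct reductions in $\mathbb P^1$. Then $r$ is potentially crystalline at $v$.
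\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{compat}, the Weil--Deligne representation can be computed at a prime $\lambda'$ of another characteristic. Assertion (1) then follows from (T2) and (T3).

(2) The eigenlines of the local monodromy split $V_\tau$ into three characters. Over a fixed finite extension $L/K_v$, the representation $V_\tau$ is independent of $\tau\in K_v^*$, and its $\lambda'$-adic version is unramified. By (T2), $r$ is crystalline over $L$. By (T1), it tends to a sum of characters as $t\to\infty$. The limit is a point of the crystalline lifting ring, whose generic fibre is smooth. Nearby points thus lie on its unique component.

For (3) and (4), take an open affinoid of the surface $x_1x_2x_3=t$ over which the Kummer cover has smooth reduction $Z$. The map $H^2_c(Z)\to H^2(Z)$ factors through the compactly supported cohomology of the whole cover \cite[\S5.7]{Hu}. If its $\alpha$-part is an isomorphism of spaces of dimension $3$, that part is therefore $r_{\alpha,\lambda'}(t)(-1)$ on an open subgroup.

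(3) Take the affinoid where $x_1,x_2,1-x_1,1-x_2$ are units. There $x_3=4s/x_1x_2$ with $s$ a unit, and $\sqrt{1-x_3}$ reduces to an Artin--Schreier cover. We obtain the cohomology of
$$L_{\alpha_1}(1-x_1)\otimes L_{\alpha_2}(1-x_2)\otimes L_\psi(s/x_1x_2)$$
in characteristic $2$. This is a hypergeometric sheaf of type $(3,2)$, so it has dimension $3$ and $H^2_c=H^2$ \cite[Thm.~8.4.2]{Ka}. Since $\psi=\pm1$, the trace of Frobenius is congruent to $(-1)^2$ modulo $2$. At each prime above $2$ there is thus a slope $0$, and by duality a slope $2$. The slopes are $0,1,2$, so $r$ is ordinary.

(4) Each root $s$ gives a critical point $x_i^0=s/(s+n_i)$ of $f=\prod(1-x_i)^{n_i}$ on the surface, and $|s|\geq1$. Put $x_i=x_i^0(1+\eta_i/s)$. Then
$$f/f(x^0)=\prod(1-\eta_i/n_i)^{n_i}=1+Q(\eta_1,\eta_2)+\cdots$$
is an integral power series. Up to a unit, the discriminant of the quadratic form $Q$ is $\sum sn_i/(s+n_i)$. This is a unit, because the reduction of $s$ is a simple root. On the polydisc $|\eta_i|\leq|\zeta_\ell-1|^{\ell/2}$, the sheaf reduces to $L_\psi(Q)$ on the affine plane, for which $H^2_c=H^2$ has dimension $1$. The three polydiscs are disjoint. Hence the monodromy operator is zero.
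\end{proof}

From now on, $\omega$ is a primitive cube root of unity.

\begin{lemma}\label{FL}
Let $\HH$ be $\HH_{(\omega,\omega,\omega)}$, twisted by a cubic Kummer sheaf so as to be unipotent at a given cusp. Let $p$ be large, $\lambda\mid p$, and $K_v/\Q_p$ unramified. If $T(t)=\tau x^p$, with $\tau\in K_v$ a unit and $x\in K_v$, $v(x)>0$, then $\HH_t\equiv V_\tau$ modulo $\lambda$. Moreover $V_\tau$ is crystalline of weights $\{-1,0,1\}$.
\end{lemma}

\begin{proof}
By purity and semistable reduction, after a substitution $T=z^e$ the sheaf $\HH(-1)$ is a subquotient of the $H^2$ of a projective semistable family of surfaces near $z=0$. This family is defined over a number field, and we spread it out. For large $p$, its $H^2$ is associated with a logarithmic Fontaine--Faltings module $M$ of weights $h_i\in[0,2]$ (\cite[Thm.~6.2]{Fa}; see also \cite{LYZ}).

By the construction in \cite[\S II]{Fa}, the sections of the associated sheaf modulo $p$ correspond to the solutions of a system
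$$X_i^p=(-p)^{h_i}\sum_j a_{ij}(w)X_j,\qquad w^p=z,$$
where $(a_{ij})$ is an invertible matrix of integral power series. As $h_i\leq2$, successive approximation lifts uniquely any solution modulo $p^{3/p}$ of the equations divided by $(-p)^{h_i}$. On the disc $v(w)\geq3/p$ the coefficients are constant to that precision. So the sheaf is geometrically constant there.

The pull-back of $\HH/\lambda$ by $T=\tau x^p$ extends over $x=0$. For $p\geq3e$, it becomes geometrically constant on $v(x)\geq1$ after extracting an $e$-th root of $x$. That cover is totally ramified at $0$, so the pull-back is itself geometrically constant. Its fibre at $0$ is $V_\tau/\lambda$, which gives the congruence.

The fibre of the $p$-adic sheaf at a unit tangent vector is associated with the Fontaine--Laffaille module $M/zM$, for the corresponding coordinate $z$. Hence $V_\tau$ is crystalline over an unramified extension, and so over $K_v$. Its weights are given by (T1) and the continuity of the Sen polynomial.
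\end{proof}

\section{Residual images}

\begin{lemma}\label{heis}
The projective geometric monodromy group of $\HH_{(\omega,\omega,\omega)}$ modulo $2$ is $H\rtimes\mu_4$, where $H=\Z[i]/3$ is the image of a Heisenberg group. The associated cover has genus $1$. For all but finitely many $t\in K$, the projective Galois image contains $H$ at one of the two points $t$ and $t/(t-1)$.
\end{lemma}

\begin{proof}
The local monodromies have projective orders $4,2,4$. So the genus is $1$, and the group is a quotient $H\rtimes\mu_4$ of the triangle group $\Z[i]\rtimes\mu_4$. By Clifford's theorem the preimage of $H$ is irreducible. As $H$ is abelian, it has order $9$.

A subgroup not containing $H$ lies in a cyclic group of order $4$ or in a copy of $S_3$. In the first case, the quotient cover has degree $9$, and elements of order $4$ and $2$ have cycle types $(1,4,4)$ and $(1,2,2,2,2)$. In the second it has degree $6$, and the types are $(2,4)$ and $(1,1,2,2)$.

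The Galois covers attached to $t$ and $t/(t-1)$ are linearly disjoint, since their unique minimal Galois subcovers are different double covers. By the Hurwitz formula, the fibre products of the quotient covers have genus $8$, $4$ or $2$, in degree $81$, $54$ or $36$. Faltings's theorem completes the proof.
\end{proof}

\begin{lemma}\label{big}
Fix $q_0$, and let $\ell$ be a large prime. Consider either $\alpha=(\omega,\omega,\omega)$ and $\lambda\mid\ell$, or $\alpha=(\omega\zeta_\ell^{n_i})_i$ and $\lambda\mid2$, the $n_i\in\F_\ell$ being distinct with non-zero sum. For all but finitely many $t\in K$, the image of $\rb_{\alpha,\lambda}(t)$ has a normal subgroup $\SL_3(\F_q)$ or $\SU_3(\F_q)$ with $q>q_0$.
\end{lemma}

\begin{proof}
The geometric group is irreducible and contains a transvection. Its generators have projective orders $(\ell,\ell,\ell)$ or $(4,\ell,\ell)$. By the classification of Mitchell and Hartley \cite{MH}, it has a normal subgroup of the stated form, and $q\to\infty$ with $\ell$.

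Take a subgroup of index $D$ of the projective group that does not contain the socle. A non-trivial element fixes at most $4D/3q$ cosets \cite{LS}. The genus of the quotient cover therefore satisfies $2g-2\geq D(3/4-2/\ell-4/q)>0$. We apply Faltings's theorem again.
\end{proof}

\partie{Part 3. Lifting theorems}

In this part $p$ is any prime, $\OO$ is the ring of integers of a large finite extension of $\Q_p$, and $k=\OO/\varpi$ is its residue field.

\section{Statements}

Let $\rb:G_K\to\GG_n(k)$ and $\Gamma=\rb(G_{F(\mu_{p^\infty})})$. A \emph{projector} of $\Gamma$ is the projector onto the eigenline of a simple eigenvalue of a semisimple element. We call $\rb$ \emph{admissible} in each of the following cases.
\begin{itemize}
\item[(a)] $p\nmid n$, the projectors span $M_n(k)$, and $H^0(\Gamma,\mathfrak{sl}_n)=H^1(\Gamma,\mathfrak{sl}_n)=0$.
\item[(b)] $p=n=3$, $\zeta_3\in F$, and $\rb(G_F)$ has projective image $\mathrm{SO}_3(\F_3)\simeq S_4$.
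\item[(c)] $p$ is odd, and $\rb=V_1\oplus V_2$ is an orthogonal sum with $\dim V_1\neq\dim V_2$. The regular semisimple elements of $\Gamma$ span $\End V_1\times\End V_2$, the element $\iota=(1,-1)$ lies in $\Gamma$, and $\zeta_p$ is not in the field cut out by $\ad\rb$.
\end{itemize}
In case (a) all lifts have a fixed determinant, of finite order prime to $p$. As $p\nmid n$, any lift with determinant of finite order can be brought to this form by a twist.

\begin{theorem}\label{lift}
Let $\rb$ be admissible, with an irreducible automorphic lift $r'$. Let $r$ be a lift to a complete discrete valuation ring $A$ over $\OO$ with finite residue field, absolutely irreducible over the fraction field. Suppose that one of the following holds after a base change.
\begin{itemize}
\item[(O)] $n=3$, and $r,r'$ are ordinary above $p$.
\item[(M)] At each finite place, $r$ and $r'$ lie on a common component of the local lifting ring. Above $p$, this means the semistable ring with the weights of $r'$.
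\end{itemize}
Then $A$ has characteristic $0$ and $r$ is automorphic.
\end{theorem}

For $n=3$ and $p\neq3$, consider the following two conditions, where $q$ is a power of $p$ exceeding an absolute constant $q_0$.
\begin{itemize}
\item[(L1)] $\Gamma$ has a normal subgroup $\SL_3(\F_q)$ or $\SU_3(\F_q)$.
\item[(L2)] $\rb=\psi\oplus\sigma$ with $\dim\sigma=2$, $\Gamma\supset1\times\SL_2(\F_q)$, and $[F(\zeta_p):F]>12$.
\end{itemize}

\begin{theorem}\label{change}
Suppose that, after a base change, $\rb$ has an automorphic lift $r_1$ that is good above $p$.
\begin{enumerate}
\item Under {\rm(L1)}, every lift of $\rb$ that is good above $p$ is automorphic.
\item Assume {\rm(L2)}, that $p$ is unramified in $F$, and that $r_1$ is PD above $p$ and Steinberg above a place $v_0\nmid p$. Let $\Sigma$ be a finite set containing $v_0$, the places above $p$ and the ramified places. For $v\in\Sigma$ choose a local lift, Steinberg at $v_0$ and crystalline of weights $\{-1,0,1\}$ above $p$. Then $\rb$ has an automorphic lift over $K$, unramified outside $\Sigma$, lying on the same components as these local lifts.
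\end{enumerate}
\end{theorem}

\section{Taylor--Wiles primes}

Keep the hypotheses of Theorem~\ref{lift}. After a base change, $F/K$ is unramified at the finite places, and $r,r'$ are unramified outside a finite set $\Sigma$ of split places. We may assume that $\Sigma$ contains the places above $p$ and that $\rb$ is locally trivial on $\Sigma$. Put $\fg=\mathfrak{sl}_n$ in case (a), and $\fg=\mathfrak{gl}_n$ otherwise. Let $\RR$ be the completed tensor product of the unrestricted lifting rings at $\Sigma$.

A Taylor--Wiles set $Q$ of level $N$ consists of split places $v\notin\Sigma$ of norm $1$ modulo $p^N$, each with a projector $e_v$ of $\rb(\mathrm{Frob}_v)$. In case (c), we take this Frobenius regular. A lift at $v$ splits into a line and a complement. We require inertia to act on the complement by scalars in case (a), and trivially otherwise. Let $R_Q$ be the deformation ring, and $R_Q^\square$ its version framed at $\Sigma$.

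For a module $M$, let $d(M)$ be the dimension of the space of classes satisfying the conditions at $Q$ and equipped with trivializations at $\Sigma$. Let $s(M)$ be the dimension of the dual Selmer group. The ring $R_Q^\square$ has $d(\fg)$ generators over $\RR$, and the Greenberg--Wiles formula gives
\begin{equation}\label{GW}
d(\fg)=s(\fg)-h^0(G_K,\fg^*(1))+g,\qquad g=|Q|-[K:\Q]\,n(n-1)/2.
\end{equation}
We impose no condition at the real places. Each contributes $\dim Z^1-\dim\fg=-n(n-1)/2$. This holds also for $p=2$, since $n$ is odd.

Let $L$ be the field cut out by $\ad\rb$ over $F(\mu_{p^\infty})$. Suppose that a dual Selmer class $c$ is non-zero on $G_L$. If the projectors span $M_n(k)$, then $c(G_L)$ pairs non-trivially with a projector $e$ of some $\gamma\in G_{F(\mu_{p^\infty})}$. After multiplying $\gamma$ by an element of $G_L$, we have $\langle c(\gamma),e\rangle\neq0$. Chebotarev's theorem then gives a prime of any level that removes $c$. The number of primes needed is bounded independently of $N$, and we may assume it constant.

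In case (a), $H^i(\Gal(L/K),\fg^*(1))=0$ for $i=0,1$, so we obtain $d(\fg)=g$.

In case (b), $S_4$ acts by signed permutation matrices. The projectors of its involutions span the symmetric matrices, and those of its elements of order $4$ supply the antisymmetric ones. The module $k^3$ is projective over $k[S_4]$. Hence $H^1(S_4\times\Z_3,\fg)$ has dimension $1$, and we reach $s(\fg)\leq1$. As $h^0(G_K,\fg^*(1))=1$, we get $d(\fg)\leq g$. This cancellation is the one used in \cite{Th3}.

In both cases $R_Q^\square$ is a quotient of $P=\RR[[x_1,\dots,x_g]]$.

\subsection{The reducible case}
In case (c), conjugation by $\iota$ grades all our rings and modules, and we denote the even and odd parts by $\pm$. We choose the universal lift equivariantly. Put
$$W=\fg^-,\qquad Y=H^1(G_{K,\Sigma},W),\qquad m=\dim Y,\qquad h=\dim H^1(G_{K,\Sigma},W^*(1)).$$
As $r'$ is irreducible, $Y\neq0$. After a base change, the subspace of classes of $Y$ that are locally trivial on $\Sigma$ has dimension $b\geq1$.

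The module $W$ has no local cohomology at $Q$, so no choice of $Q$ removes the $h$ odd obstructions. We show that $Q$ can make the corresponding equations generic instead. Let $R'_Q$ be the quotient of $R^\square_Q$ by its odd framing variables.

\begin{proposition}\label{pres}
For sets $Q$ of fixed size and arbitrarily large level, $R'_Q$ is a graded quotient of a fixed ring
$$P=\RR[[x_1,\dots,x_a,\ y_1,\dots,y_b,\ (A_{ij})_{i\leq h,\,j\leq m}]]\Big/\Bigl(z_i-\sum_jA_{ij}u_j\Bigr)_{i\leq h}.$$
The $x_i,A_{ij}$ are even and the $y_j$ are odd. We have $u_j=y_j$ for $j\leq b$, while the other $u_j$ and the $z_i$ lie in $\RR^-$. Moreover $a+b+hm-h=g-|\Sigma|\dim W$.
\end{proposition}

\begin{proof}
The ring $D=R_Q/\mm^+R_Q=k\oplus Y^*$ does not depend on $Q$. On $G_F$, its lift $r_D$ takes values in the algebra $\fa=\fg^+\oplus(W\otimes Y^*)$.

\emph{The residually regular elements of $r_D(G_{F(\mu_{p^\infty})})$ span $\fa$.} Their span surjects onto $\fg^+$. It contains $\fg^+(\gamma-1)$ for each $\gamma$ in the kernel of reduction, and these subspaces generate a two-sided ideal
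$$\Hom(V_1,V_2)\otimes B_1\ \oplus\ \Hom(V_2,V_1)\otimes B_2,\qquad B_i\subset Y^*.$$
Complex conjugation gives $B_1=B_2$. A class of $Y$ killed by $B_1$ vanishes on $G_L$. It is then zero, since $\iota$ is central and acts by $-1$ on $W$. So $B_1=Y^*$, as claimed.

Each of these elements is a $k$-linear combination of its projectors. Moreover $\zeta_p$ is not in the field cut out by $\ad r_D$, which is a $p$-extension of that of $\ad\rb$. So no subquotient of $\fa^*(1)$ has invariants, or classes inflated from the field cut out by $\ad r_D$ and $\mu_{p^\infty}$. The Chebotarev argument above, applied to $\fa$, gives sets $Q$ with $s(\fa)=0$. Then $s(\fg^+)=0$ too, while $s(W)=h$. The local terms in the Greenberg--Wiles formula are additive, so
\begin{equation}\label{count}
d(\fa)=d(\fg^+)+m\,(d(W)-h),\qquad d(\fg^+)+d(W)=g+h.
\end{equation}

\emph{The Jacobian.} Present $R_Q^\square$ minimally over $\RR$. There are $d(\fg^+)$ even variables $x$. The odd variables are the odd framing variables and $y_1,\dots,y_b$. The obstruction map is equivariant, and the odd part of the obstruction space has dimension $h$ by Poitou--Tate duality. The conditions at $Q$ are even equations. So the ideal of relations is generated by even elements and by $h$ odd elements $f_1,\dots,f_h$.

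The graded $\RR$-derivations $R_Q^\square\to D$ form a space of dimension $d(\fa)$. Such a derivation sends the even variables to $k$ and the odd ones to $Y^*$. Since $\mm^+$ vanishes in $D$, the only constraint is the vanishing of
$$J=(\partial f_i/\partial x):k^{d(\fg^+)}\longrightarrow(Y^*)^h.$$
Thus $d(\fa)=d(\fg^+)-\operatorname{rank}J+m\,d(W)$. By \eqref{count}, $J$ is surjective.

\emph{The normal form.} Set the odd framing variables to zero, and put $B=\RR[[x,y]]$. Complete the $y_j$ to a basis $(u_j)$ of $Y^*$ by elements of $\RR^-$. By minimality, $f_i\equiv z_i$ modulo $\mm^+B^-$ for some $z_i\in\RR^-$. By Nakayama's lemma, the $u_j$ and the $f_i$ generate $B^-$ over $B^+$. After an invertible change of the $f_i$, we therefore have $f_i=z_i-\sum A_{ij}u_j$ with $A_{ij}\in\mm^+$.

The surjectivity of $J$ says that the $A_{ij}$ have independent linear terms in $x$. So they can be taken among the variables. Finally, the $z_i$ and $u_j$ can be chosen from finite sets, and we pass to a subsequence of levels.
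\end{proof}

\section{Proof of Theorem~\ref{lift}}

\subsection{Local rings}
Under (M), add a place to $\Sigma$ so as to make the level neat. Let $\Lambda=\OO$, and let $\Rl$ be the completed tensor product of the local rings in the statement. Being pure, $r'$ lies on a unique component of $\Rl$ \cite[\S3.3]{BG}.

Under (O), make a base change after which the completions above $p$ have large degree, and inertia is unipotent at the other places of $\Sigma$. We also ask that all these completions contain enough $p$-power roots of unity. Let $\Lambda$ be the Iwasawa algebra of the torsion-free quotient of the compact diagonal torus at $p$, taken modulo the centre in case (a). Above $p$, use the ordinary lifting ring over $\Lambda$. Elsewhere use Taylor's rings, with trivial inertial characters or with distinct characters $\chi$ of $p$-power order and product $1$. This gives rings $\Rl=\Rl^1$ and $\Rl^\chi$ with the following properties:
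\begin{itemize}
\item they are equal modulo $\varpi$, and their generic points have characteristic $0$;
\item $\Spec\Rl^\chi$ is irreducible;
\item each generic point of $\Rl^1/\varpi$ lies on only one component of $\Rl^1$.
\end{itemize}
See \cite[\S3]{Ta}, \cite[\S3.3]{Th2}, and \cite[\S5]{BCGP} for $p=2$. As $p\nmid n$ in case (a), fixing the determinant only removes a twisting factor.

In all cases $\Rl$ is equidimensional, of dimension
$$\dim\Lambda+|\Sigma|\dim\fg+[K:\Q]\,n(n-1)/2.$$
Let $S_\infty$ be the power series ring over $\Lambda$ in $|Q|$ variables and the framing variables, keeping only the even ones in case (c). Put $R_\infty=P\widehat\otimes_\RR\Rl$. Let $U=\Spec R_\infty$ in cases (a) and (b). In case (c), let $U$ be the open set where some $u_j$ is non-zero; it contains all irreducible lifts. Then:
\begin{itemize}
\item[$(*)$] For each irreducible closed $Z\subset\Spec\Rl$, its preimage $U_Z$ in $U$ is irreducible and dominates $Z$. The closure of $U_Z$ has dimension $\dim S_\infty-\dim\Rl+\dim Z$.
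\end{itemize}
This is clear in cases (a) and (b). In case (c) it follows from Proposition~\ref{pres} and Lemma~\ref{alg} of the Appendix.

\subsection{Patching}
We use forms on the definite unitary group of rank $n$ that is quasi-split at all finite places, localized at $\rb$. They have fixed central character in case (a). Under (M) they have the weight of $r'$ and Iwahori level above $p$. Under (O) we take Hida families \cite[\S2]{Ge}.

The modules at level $Q$ are those of \cite[\S\S5--8]{Th1}. They are free over the group algebra over $\Lambda$ of the diamond operators at $Q$, and their coinvariants are the module $M$ of the original level. Under (O) the level may not be neat, and we proceed as in \cite[\S7]{KW}. Let $p^e$ bound the $p$-part of the orders of the elements of the finite arithmetic stabilizers; our base changes do not alter this bound. Take $\chi$ trivial on $p^e$-torsion, and divide the diamond groups by their $p^e$-torsion. The stabilizers then act trivially, which is what the freeness argument requires.

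In cases (a) and (b), the deformation ring acts on these modules. In case (c), the subring generated by characteristic polynomials acts \cite[\S4]{Th2}, and this is the even subring \cite[Prop.~3.2]{ANT}. Write $R_\infty^+=R_\infty$ in the first two cases. Patching gives an $R_\infty^+$-module $M_\infty$, finite free over $S_\infty$, whose quotient by the augmentation ideal is $M$. Under (O) we also get $M_\infty^\chi$, with $M_\infty^\chi/\varpi\simeq M_\infty/\varpi$.

By the support of such a module we mean the preimage of its support in $\Spec R_\infty$. It is finite over $S_\infty$, and all its components have dimension $\dim S_\infty$. By $(*)$, a component of the support that meets $U$ is the closure of $U_Z$ for some component $Z$ of $\Rl$. The point $r'$ provides one.

Under (M), this $Z$ is the unique component through $r'$, so $r\in U_Z$.

Under (O), we follow Taylor's argument \cite{Ta}. By $(*)$, $U_Z$ has points of characteristic $p$. So the support of $M_\infty^\chi$ meets $U^\chi$, and hence contains it. Therefore the support of $M_\infty$ contains all characteristic $p$ points of $U$. Let $Z'$ be any component of $\Rl$, and $Z''$ a component of its special fibre. A component of the support containing $U_{Z''}$ must be the closure of $U_{Z'}$, since $Z''$ lies only on $Z'$. So the support contains $U$.

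In both cases $r$ is in the support of $M_\infty$, hence in that of $M$. Now $M$ is finite over $\Lambda$, and $\Lambda\to A$ factors through $\OO$. So $A$ has characteristic $0$. The point $r$ comes from a classical form, by Hida's control theorem under (O). Its transfer to $\GL_n$ is cuspidal because $r$ is irreducible. \qed

\section{Proof of Theorem~\ref{change}}

We follow the plan of \cite[\S4]{BLGGT}. A \emph{datum} is a choice of components of the local lifting rings, for regular weights above $p$, at a finite set of places; lifts are required to be unramified elsewhere. Under (L2) we only use data that are Steinberg above $v_0$, and of one of two kinds above $p$. Either they are Fontaine--Laffaille, or $\rb$ and $\overline\epsilon$ are locally trivial and they are the crystalline components of $\epsilon^3\oplus1\oplus\epsilon^{-3}$.

\begin{lemma}\label{exist}
Each such datum is realized by an absolutely irreducible lift to a complete discrete valuation ring $A$.
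\end{lemma}

\begin{proof}
We have $H^0(G_K,\fg^*(1))=0$, so the deformation ring has dimension at least $1$ \cite[Thm.~B]{BG}. For $p=2$ one includes the real places among the framed places, as in \cite[\S4]{KW}; their lifting rings are smooth of relative dimension $5$, and the count is the same. We thus get a non-constant lift $r$ to some $A$. Under (L1) it is irreducible. Under (L2), suppose that it is not, so that $r=\psi_A\oplus\sigma_A$.

If $A$ has characteristic $0$, then $\sigma_A$ is regular and PD, hence potentially automorphic \cite[Thm.~4.5.1]{BLGGT}. Both summands are then pure of weight $0$ above $v_0$. This is incompatible with Frobenius eigenvalues in the ratio $1:q_{v_0}:q_{v_0}^2$.

If $A$ has characteristic $p$, then $\psi_A$ is constant on inertia above $p$, so constant by class field theory. Above $p$, $\sigma_A$ is Fontaine--Laffaille, or triangular with unipotent inertia. Over a finite extension, the corresponding deformation ring of $\sigma$ is finite over $\OO$, respectively over the Iwasawa algebra. This follows from potential automorphy \cite[Prop.~3.3.1, Thms.~4.3.1, 4.5.1]{BLGGT} and \cite[\S\S8, 10]{Th1}. So $\sigma_A$ has finite image and constant traces. It is therefore constant, a contradiction.
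\end{proof}

\begin{lemma}\label{tensor}
Let $r$ be an irreducible lift realizing a datum, and $r'$ an irreducible automorphic lift over a base change. Suppose that at each finite place one of the following holds:
\begin{itemize}
\item $r$ and $r'$ potentially lie on a common component;
\item the place is above $p$ and both components are PD, one of weights $\{-1,0,1\}$ and the other of weights $\{-3,0,3\}$.
\end{itemize}
Then $A$ has characteristic $0$ and $r$ is automorphic.
\end{lemma}

\begin{proof}
After a base change, the PD components contain sums of characters. Take a totally real cyclic cubic extension of $K$, split at the relevant places and disjoint from the fields at hand. Let $E$ be its compositum with $F$. As in the proof of \cite[Prop.~4.1.1]{BLGGT}, choose congruent conjugate self-dual algebraic characters of $G_E$, with inductions $I$ and $I'$, as follows.
\begin{itemize}
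\item At a place of the second kind, $I$ is potentially on the component of $r'$, and $I'$ on that of $r$.
\item At the other places above $p$, the two characters have the same weights, chosen to make the tensor products regular.
\item Above an auxiliary split place of $F$, the residual character is ramified at exactly one place of $E$, with inertia of large prime order $l\neq p$.
\end{itemize}
Then $r'\otimes I'$ is automorphic by cyclic induction, and it satisfies (M) with $r\otimes I$. Both are irreducible, thanks to the auxiliary place. We check that $\rb\otimes\overline I$ is admissible.

Its group $\Gamma'$ contains $G\times\mu_l^3$, where $G$ is the perfect group in (L1) or (L2). So $\Gamma'$ spans $M_9$ or $M_3\times M_6$. A non-zero linear form on this algebra is non-zero on at least $1/81$ of $\Gamma'$, as one sees by translating a basis. On each coset of $G\times\mu_l^3$, the proportion of non-regular elements is $O(1/q+1/l)$. Indeed, outside a proportion $O(1/q)$, the eigenvalues on $\rb$ have distinct cubes. The eigenvalues on $\overline I$ either differ by the cube roots of unity or vary independently in cosets of $\mu_l$. For large $q_0$ and $l$, the regular semisimple elements therefore span.

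Under (L1), the elements acting on $\rb$ by scalars form a normal subgroup of order prime to $p$, whose invariants in $\mathfrak{sl}_9$ are $\mathfrak{sl}_3$. Also $H^i(G,\mathfrak{sl}_3)=0$ for $i=0,1$ \cite{JP}. So (a) holds.

Under (L2), $\iota\in G$. Complex conjugation inverts $\psi$, $\det\sigma$ and the characters of $\overline I|_{G_E}$, but it fixes $\overline\epsilon$. On the common kernel of these characters, the image of $\sigma$ has abelianization of order at most $2$. If $\overline\epsilon$ factored through $\rb\oplus\overline I$, it would thus have order at most $4$ on $G_E$, and at most $12$ on $G_F$. So (c) holds. The same arguments show that $\rb$ itself is admissible.

By Theorem~\ref{lift}, $A$ has characteristic $0$ and $r\otimes I$ is automorphic. So is $r$, by \cite[Lemmas 2.2.2, 2.2.4]{BLGGT}.
\end{proof}

We can now prove Theorem~\ref{change}. In (1), let $r$ be the given lift. In (2), let $r$ be given by Lemma~\ref{exist}. Make a base change over which $r_1$ is defined and $\rb$, $\overline\epsilon$ are locally trivial above $p$. In the datum of $r_1$, replace the PD components above $p$ by the crystalline component of $\epsilon^3\oplus1\oplus\epsilon^{-3}$. Do the same in the datum of $r$.

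Lemma~\ref{exist} gives ordinary lifts $r_2$ and $r_3$ realizing these two data. Then $r_2$ is automorphic by Lemma~\ref{tensor}, $r_3$ by Theorem~\ref{lift}(O), and $r$ by Lemma~\ref{tensor}. \qed

\medskip
The next lemma supplies $r_1$ when $p\geq5$.

\begin{lemma}\label{type}
Let $p\geq5$, and let $r$ be automorphic of weights $\{-1,0,1\}$ and Steinberg at $v_0\nmid p$. After a base change, $r$ is congruent to an automorphic representation of the same weights that is Steinberg above $v_0$ and PD above $p$.
\end{lemma}

\begin{proof}
After a base change, $r$ is semistable above $pv_0$ and these places split in $F$. Descend to a definite unitary group given by a division algebra above $v_0$ \cite[Ch.~14]{Ro}. Take neat level, maximal above $v_0$ and pro-$p$ Iwahori above $p$.

An affine generic character of the pro-$p$ Iwahori subgroup is trivial modulo $\varpi$. So there is a congruent eigenform transforming by such characters. It is supercuspidal above $p$ \cite[\S9]{GR} and Steinberg above $v_0$. Its Galois representation is potentially crystalline, hence PD by \cite{BLL}.
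\end{proof}

\partie{Part 4. The modular method}

We prove Theorem~\ref{general}. Enlarge $S$ by odd primes other than $\fq$, so that the ring of $S$-integers is principal. Write $t=-a/c$, where $a,b,c$ are coprime $S$-integers with $a+b+c=0$. By \eqref{div}, their valuations outside $S$ are multiples of $p$.

\section{The Frey curve}

\begin{lemma}\label{odd}
Theorem~\ref{general} holds if $\fq\nmid2$.
\end{lemma}

\begin{proof}
This is the classical argument. Suppose that $\fq\mid abc$. The curve $y^2=x(x-a)(x+b)$ is semistable outside $2$ and $S$, and its invariant satisfies $v_\fq(j)\leq-2p$. For large $p$ it is modular and its $p$-torsion is irreducible. Its $p$-torsion then arises from a Hilbert newform $f$ of weight $2$ and bounded level \cite[Thms.~5--7]{FS}. We have $a_\fq(f)\equiv\pm(N\fq+1)$ modulo a prime above $p$. There are finitely many $f$, and equality is impossible for a cusp form. So $p$ is bounded.
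\end{proof}

Now suppose that the theorem fails at a prime $\PP\mid2$ for infinitely many $p$. Add the primes above $3$ to $S$. Permuting $a,b,c$, we may assume $v_\PP(t)\geq p$. In particular, $t$ eventually avoids any given finite set. Replacing $t$ by $t/(t-1)$ preserves our hypotheses.

Put $F=K(\omega)$. For $\lambda\mid p$, define the \emph{Frey representation}
$$\rho=r_{(\omega^2,\omega^2,\omega^2),\lambda}(t)\otimes\kappa.$$
Here $\kappa$ is the cubic Kummer character of $c$ or of $c^{-1}$, whichever cancels the scalar part of the monodromy at $\infty$. By (T3) and Lemma~\ref{FL}, the following hold for large $p$.
\begin{itemize}
\item[(F1)] $\rho$ is Steinberg at $\PP$.
\item[(F2)] $\overline\rho$ is unramified outside $S$ and $p$. In particular, it is unramified at $\PP$.
\item[(F3)] At each $v\mid p$, $\overline\rho$ has a crystalline lift of weights $\{-1,0,1\}$. If $v\nmid abc$, this lift is $\rho$ itself.
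\end{itemize}

\section{Automorphy of $\rho$}

\begin{proposition}\label{aut}
For large $p$, and after possibly replacing $t$ by $t/(t-1)$, the representation $\rho$ is automorphic.
\end{proposition}

Fix a prime $\ell>6[K:\Q]+7$, prime to $S$ and large enough for Lemma~\ref{big}. By (F1) and solvable descent, we may work over $K\cdot\Q(\mu_{12\ell})^+$. By Lemma~\ref{heis}, we may assume that the projective image modulo $2$ at $t$ contains $H$. Put
$$u=-\frac{4t}{(1-t)^2}.$$
The pull-back of $\HH_{(\omega,\omega,-\omega)}$ by this map is unramified at $t=-1$ and regular unipotent at $0$ and $\infty$. At $t=1$ its monodromy is $\omega$ times a transvection. By Levelt's theorem, it is a twist of $\HH_{(\omega^2,\omega^2,\omega^2)}$; this is Whipple's quadratic transformation. The twisting character has weight $0$, hence finite order. So it suffices to treat $r_{(\omega,\omega,-\omega)}(u)$.

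By \eqref{div}, at each $v\mid2$ one of the following holds:
\begin{equation}\label{tri}
v(u)=v(4),\qquad v(u)\geq p,\qquad v(u)\leq v(4)-2p.
\end{equation}
The second case holds at $\PP$, so all the systems below are Steinberg there.

\subsection{The system $r_{(\omega,\omega,\omega)}(u)$}
By \eqref{tri} and Lemma~\ref{local}(1), its $2$-adic member is ordinary. Its reduction is that of $r_{(\omega,\omega,-\omega)}(u)$, whose projective image contains $H$. It is admissible of type (a). Indeed, $H$ is normal of odd order with no invariants in $\mathfrak{sl}_3$, and the projectors of a Heisenberg group span $M_3$. By Theorem~\ref{lift}(O), it is enough to find an ordinary automorphic lift. We use a variant of Wiles's change of prime.

Put $\beta=(-\omega,i\omega,-i\omega)$, which is congruent to $(\omega,\omega,\omega)$ modulo the prime above $2$. Modulo the prime above $3$ it is $(-1,i,-i)$. By Levelt's theorem, the geometric monodromy modulo $3$ is $S_4$ in its standard representation, with generators of orders $3,2,4$. Since $\operatorname{Aut}(S_4)=S_4$, this defines an $S_4$-cover of $X$ over the totally real base field.

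At a real point, complex conjugation inverts the loops around the two adjacent cusps. One of these has order greater than $2$. So complex conjugation is non-trivial in $S_4$.

Let $C$ be the form of the genus $1$ cover of Lemma~\ref{heis} that has a rational point above $u$. If a point of $C$ lies above $u'$, the representations modulo $2$ at $u$ and $u'$ agree up to twist over its field of definition. The nine points above $0$ form an orbit of $H$, which acts by the translations of order $3$. Three times any of them is a Galois-invariant divisor class, and it is rational because $C$ has a rational point. So $C$ is a plane cubic with these nine points as flexes.

After a base change, the flexes are rational over the completions above $6$. Choose a line close to a flex tangent at each of these places, and meeting $C$ in three real points at each real place. Its intersection with $C$ generates a solvable totally real extension. Let $u'$ be the image of one of the three points. The $S_4$-cover is geometrically disjoint from $C$, because their double subcovers have different branch points. By Hilbert's irreducibility theorem with weak approximation, we can choose the line so that the extension preserves the image modulo $2$, and $r_\beta(u')$ is of type (b) modulo $3$.

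By Lemma~\ref{local}(1), the $2$-adic and $3$-adic members of $r_\beta(u')$ are ordinary. By the theorem of Langlands and Tunnell, the totally odd $S_4$-extension at $u'$ comes from a Hilbert form of weight $1$. After a base change this form is unramified above $3$, so it lies in a Hida family \cite{Wi}. Take a member of weight $2$. A twist of its adjoint lift, in the sense of Gelbart and Jacquet, is an ordinary automorphic lift of $r_\beta(u')$ modulo $3$.

Theorem~\ref{lift}(O) at $3$ shows that $r_\beta(u')$ is automorphic. The same theorem at $2$ then shows that $r_{(\omega,\omega,\omega)}(u)$ is automorphic.

\subsection{Three congruences}
By Lemma~\ref{odd}, $u$ is a unit at the primes of $K$ above $\ell$. At each of them, the discriminant of $s^3-u\prod(s+n_i)$, as a binary cubic, reduces to a non-zero polynomial of degree $6$ in the $n_i$. As $\ell>6[K:\Q]+7$, we can choose distinct non-zero $n_i\in\F_\ell$, with non-zero sum, at which none of these polynomials vanishes. Put $\gamma_i=\omega\zeta_\ell^{n_i}$, and consider the congruences
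$$(\omega,\omega,\omega)\ \underset{\ell}{\equiv}\ (\gamma_1,\gamma_2,\gamma_3)\ \underset{2}{\equiv}\ (\gamma_1,\gamma_2,-\gamma_3)\ \underset{\ell}{\equiv}\ (\omega,\omega,-\omega).$$
There are finitely many possible $n_i$. So, for large $p$, the three residual representations at $u$ satisfy (L1) by Lemma~\ref{big}; for the last one, apply that lemma at $t$. We use Theorem~\ref{change}(1) three times.
\begin{enumerate}
\item The second system is PD above $\ell$, by Lemma~\ref{local}(4). Lemma~\ref{type}, applied to the first system, provides $r_1$. So the second system is automorphic.
\item The second and third systems are good above $2$, by \eqref{tri} and Lemma~\ref{local}(1)--(3). So the third is automorphic.
\item The fourth system is a twist of $r_{(\omega^2,\omega^2,\omega^2)}(t)$, which is crystalline above $\ell$ by Lemma~\ref{odd}. Lemma~\ref{type} again provides $r_1$. So the fourth is automorphic.
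\end{enumerate}
This proves Proposition~\ref{aut}. \qed

\section{Level lowering and end of the proof}

At a place of $S$, inertia becomes unipotent over the field cut out by the representation modulo a fixed prime of another characteristic. That field has bounded degree. So any lift on the same local component as $\rho$ has bounded conductor. By Harish-Chandra's finiteness theorem, the automorphic representations produced below belong to a finite set independent of $p$.

By (F3) and Fontaine--Laffaille theory, the three tame inertia characters of $\overline\rho$ above $p$ have exponents in $\{-1,0,1\}$, distinct at each embedding. For large $p$, it follows that
\begin{equation}\label{ratio}
\text{the ratio of any two of them has order greater than }5.
\end{equation}
We distinguish three cases, and show that $p$ is bounded in each.

\subsection{$\overline\rho$ is absolutely irreducible}
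It remains so on $G_{F(\zeta_p)}$. Otherwise $\overline\rho\simeq\overline\rho\otimes\overline\epsilon^{(p-1)/3}$, contrary to \eqref{ratio}. By (F2), (F3) and \cite[Thm.~4.3.1]{BLGGT}, extended to non-split places in \cite[\S5]{BG}, there is a lift that is unramified outside $S$ and $p$, crystalline of weights $\{-1,0,1\}$, and on the components of $\rho$ at $S$. It is automorphic by Proposition~\ref{aut}, Lemma~\ref{type} and \cite[Thm.~4.2.1]{BLGGT}.

This lift is unramified at $\PP$, so the ratios of its Frobenius eigenvalues there have absolute value $1$. By (F1), one of these ratios is congruent to the norm of a prime of $F$ above $\PP$. As the lift belongs to a finite set of systems, $p$ is bounded.

\subsection{$\overline\rho$ has a constituent of dimension $2$ with large image}
Suppose that a constituent $\sigma$ of dimension $2$ has image containing $\SL_2(\F_p)$. The perfect pairing splits $\overline\rho$ as $\psi\oplus\sigma$, and (L2) holds. Apply Lemma~\ref{type} and Theorem~\ref{change}(2), with $v_0=\PP$. As local lifts, take $\rho$ at $S\cup\{\PP\}$ and those of (F3) above $p$.

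We obtain an automorphic lift in a finite set of compatible systems. These systems are Steinberg at $\PP$, hence irreducible. An irreducible representation of dimension $3$ is of type A, so by \cite{Hui} they are residually irreducible at all but finitely many primes. Hence $p$ is bounded.

\subsection{The remaining case}
By Dickson's classification and \eqref{ratio}, $\overline\rho^{\mathrm{ss}}$ is now a sum of characters $\psi_1,\psi_2,\psi_3$ over an extension $F_1/F$ of degree at most $2$, unramified outside $S$. There are finitely many such $F_1$. For a fixed integer $e\geq1$, the $\psi_i^e$ are unramified outside $p$. By class field theory,
$$\psi_i((\gamma))^e\equiv\prod_{\tau:F_1\to\overline\Q}\tau(\gamma)^{e\,n_{i,\tau}},\qquad n_{i,\tau}\in\{-1,0,1\},$$
for $\gamma\in F_1^*$ prime to $p$.

Suppose that this case occurs for infinitely many $p$. We may assume that $F_1$ and the $n_{i,\tau}$ are fixed. When $\gamma$ is a unit, the congruence forces the product to equal $1$. So $(n_{i,\tau})_\tau$ is the infinity type of an algebraic Hecke character, of some weight $w_i$.

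Let $\gamma$ generate a power of a fixed prime not above $2$ or $S$. By Lemma~\ref{odd}, $\rho$ has good reduction there. Its Frobenius eigenvalues lie in a finite set of algebraic numbers of absolute value $1$, which gives $w_i=0$. Now let $\gamma$ generate a power of a prime above $\PP$. By (F1), two of the $w_i$ differ by $2$, a contradiction.

This proves Theorem~\ref{general}, and with it Theorem~\ref{main}. \qed

\section{Proof of Corollary~\ref{cubic}}

Let $K$ be a totally real cubic field over which the asymptotic theorem fails. By Theorem~\ref{main}, $2$ is inert; let $v$ be its valuation. By Theorem~\ref{general}, the Frey curves have potentially good reduction at $2$ for large $p$.

By \cite[Thm.~9]{FS}, their $p$-torsion is that of an elliptic curve taken from a finite set. This curve has full $2$-torsion, its invariant $j'$ is integral outside $2$, and either $v(j')<0$ or $3\nmid v(j')$. The first alternative would give inertia of order divisible by $p$, so it is excluded.

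Choose a Legendre parameter $\lambda$ of this curve with $v(1-\lambda)=0$ and $v(\lambda)\geq0$. Both $\lambda$ and $1-\lambda$ are units outside $2$. If $v(\lambda)>0$, then $v(j')=8-2v(\lambda)$. So $v(\lambda)\in\{0,2,3\}$. Hence $\lambda$ generates $K$, and its minimal polynomial $f=X^3+aX^2+\cdots$ satisfies
$$f(0)\in\{\pm1,\pm8^2,\pm8^3\},\qquad f(1)=\pm1.$$

For each choice of $f(0)$ and $f(1)$, the discriminant of $f$ is a monic quartic in $\Z[a]$. It has no rational root: such a root would give an $f$ with integer roots, all in $\{0,2\}$, so that $f(0)\in\{0,-8\}$. A quartic without rational roots has no root modulo the primes of a set of positive density. All these primes are unramified in $K$. By \cite{DH}, the cubic fields unramified at such a set of primes have density $0$. \qed

\partie{Part 5. Appendix}

\begin{lemma}\label{alg}
Let $D$ be a complete Noetherian local domain with finite residue field. Put
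$$B=D[[x_1,\dots,x_a,\ y_1,\dots,y_b,\ (A_{ij})_{i\leq h,\,j\leq m}]],\qquad 1\leq b\leq m.$$
Let $u_j=y_j$ for $j\leq b$, and let the other $u_j$ and $z_1,\dots,z_h$ lie in $\mm_D$. Let $U$ be the open subset of $\Spec B/(z_i-\sum_jA_{ij}u_j)$ where some $u_j$ is non-zero. Then $U$ is irreducible and dominates $\Spec D$, and its closure has dimension $\dim B-h$.
\end{lemma}

\begin{proof}
If the $A_{ij}$ are treated as polynomial variables, the analogous open set is an affine space bundle over an open subset of $\Spec D[[x,y]]$. Completion is flat, so $U$ is flat over $D[[x,y]]$. In particular, the locus $y_1\neq0$ is dense in $U$.

Let $D_1$ be the power series ring over $D$ in all the variables except $y_1$ and the $A_{i1}$. Put $c_i=z_i-\sum_{j\geq2}A_{ij}u_j\in\mm_{D_1}$, and consider the $\Z$-graded domain
$$E=D_1[y_1,\ c_1/y_1,\dots,c_h/y_1]\subset D_1[y_1^{\pm1}].$$
Let $\widehat E$ be its completion at the homogeneous maximal ideal $\mathfrak n$. The locus $y_1\neq0$ is $\Spec\widehat E[1/y_1]$. By the dimension formula, $\dim\widehat E=\dim D_1+1=\dim B-h$.

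The normalization $E'$ of $E$ is finite and graded. Its part of degree $0$ is a domain finite over $D_1$, hence local. In the finite ring $E'/\mathfrak nE'$, homogeneous elements of non-zero degree are nilpotent. So $E'$ has only one maximal ideal above $\mathfrak n$. As $E$ is excellent, $\widehat E$ is a domain. Thus $U$ is irreducible and non-empty, and it dominates $\Spec D$ by flatness.
\end{proof}

\end{document}
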